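\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\usepackage[ruled]{algorithm}
\usepackage{hyperref}

\def\E{\mathrm E}
\def\P{\mathrm P}
\def\var{\mathrm{Var}}
\def\cov{\mathrm{Cov}}
\def\vol{\mathrm{vol}}
\def\area{\mathrm{area}}
\def\R{\mathbb R}
\def\D{\mathcal D}
\def\one{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\Large Reflective Epigraph Sampling:\\[3pt] Log-Concave Distributions with Nearly Linear Query Complexity}

\vspace{.1in}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Known algorithms for sampling an isotropic log-concave distribution on $\R^n$ with no smoothness, such as the uniform distribution on a convex body, use about $n^2$ oracle queries from a warm start. We determine, up to logarithmic factors, how much can be saved when the oracle also returns subgradients or separating hyperplanes. We propose Reflective Epigraph Sampling (RES). An auxiliary height makes the potential linear, a Gaussian momentum is reflected in whatever hyperplane the oracle returns, and the momentum is negated if the reflection fails. Generalized detailed balance then holds exactly, and negations are provably rare. RES uses $O(n\log^{5/2}n)$ queries for constant accuracy, and we prove that every algorithm needs $\Omega(n/\log n)$. For a well-rounded convex body with a separation oracle, we also obtain a sample from a cold start with $\tilde O(n^{3/2})$ queries and a $(1\pm\varepsilon)$ volume estimate with $\tilde O(n^2/\varepsilon^2)$ queries.
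\end{abstract}

\section{Introduction}

Many computational problems require a draw from a density
\[
\pi(x)\propto \exp\{-f(x)\},\qquad x\in\R^n,
\]
where the potential $f:\R^n\to\R\cup\{+\infty\}$ is convex and lower semicontinuous. No smoothness is assumed. The basic example is the uniform distribution on a convex body $K$, for which $f$ is $0$ on $K$ and $+\infty$ elsewhere. We access $f$ through a \emph{first-order oracle}. At a point $x$, the oracle returns $f(x)$ together with a subgradient. If there is no subgradient, it returns a unit vector $\nu$ such that $\ip{\nu}{x'-x}\le0$ whenever $f(x')<\infty$. The answer may be any Borel function of $x$ with these properties. For a convex body, this is the usual separation oracle. We work with exact real arithmetic and count queries.

This problem has been studied since the volume algorithm of \cite{DFK91}, mostly with oracles that return only membership or function values. For an isotropic target and a warm start, the best bounds are $\tilde O(n^2)$ queries \citep{KLS97,KVZ24,KV25a}. Much less is needed for smooth, well-conditioned potentials \citep{OpenAI26}. Without smoothness, however, the guarantees known to us remain quadratic even with a first-order oracle, and it has been open whether such an oracle lowers the exponent, and to what value. See Section~\ref{sec:related} for details.

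In this work, we show that the exponent is one. We propose Reflective Epigraph Sampling (RES), which samples any isotropic log-concave distribution from a warm start with $\tilde O(n)$ first-order queries (Theorem~\ref{thm:warm} and Corollary~\ref{cor:iso}). We also prove that $\Omega(n/\log n)$ queries are necessary (Theorem~\ref{thm:lower}). By annealing, RES reduces the cost of estimating the volume of a well-rounded body from $\tilde O(n^3)$ membership queries \citep{CV18} to $\tilde O(n^2)$ separation queries (Theorem~\ref{thm:cold}).

The design shares its Gaussian momentum and momentum negation with Discrete Hamiltonian-Assisted Metropolis Sampling (DHAMS) of \cite{ZT25}. That sampler attaches a Gaussian momentum to a target for which no Hamiltonian flow is available. It is rejection-free for linear potentials, and it stays exact for other potentials by negating the momentum upon rejection. A similar principle applies to nonsmooth convex potentials. On the epigraph of $f$ the potential is linear, so a rejection can occur only at the boundary. There, negation keeps the sampler exact, however crude the hyperplane supplied by the oracle.

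Two properties of RES give the upper bound. First, its trajectories mix in the ballistic time, the square root of the Poincar\'e constant, with no further dependence on the dimension. We prove this directly for the discrete algorithm, using nothing about the oracle except that its hyperplanes separate. Second, the step size enters the cost only through its logarithm, because the free stretches of a trajectory can be crossed by bisection. The cost is therefore governed by the number of collisions with the boundary, which is $O(n)$ per unit time.

\paragraph{Notation.}
We write $|\cdot|$ for the Euclidean norm, $B(c,r)$ for a closed ball, and $\gamma$ for the standard Gaussian distribution. A distribution is \emph{isotropic} if it has mean $0$ and covariance $I$. It is \emph{$M$-warm} for $\pi$ if it is at most $M\pi$. The Poincar\'e constant of $\pi$ is the least $\tau^2$ such that $\var_\pi(\varphi)\le\tau^2\E_\pi|\nabla\varphi|^2$ for all Lipschitz $\varphi$. The letters $C,c$ denote positive absolute constants that may change between occurrences, and $\tilde O$ hides powers of logarithms of the parameters. Throughout, $n\ge2$, and all proofs are in the Supplement.

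\section{Related Methods}\label{sec:related}

\subsection{Generalized Metropolis--Hastings}

Let $\bar\Pi$ be a distribution of a state $q$ and a momentum $v$ that is invariant under $J(q,v)=(q,-v)$. In generalized Metropolis--Hastings sampling \citep{ST23}, the backward move starts from the negated momentum, and a rejection sends $(q,v)$ to $(q,-v)$. The resulting chain satisfies \emph{generalized detailed balance}: its time reversal is its conjugate by $J$. \cite{ZT25} use this framework for discrete targets. For a deterministic transition $\Psi$, the condition says that $J\Psi$ is an involution preserving $\bar\Pi$.

\subsection{Samplers in the Oracle Model}

The ball walk \citep{KLS97} and the In-and-Out sampler \citep{KVZ24} move diffusively. In an isotropic body they take steps of size about $1/n$ in each coordinate, which leads to $\tilde O(n^2)$ queries when combined with the isoperimetric bound of \cite{Klartag23}. \cite{KV25a} treat general log-concave densities by passing to the epigraph, as we do, and \cite{KV25b} improve the cost from a cold start. \cite{DL25} use projection and separation oracles inside a proximal sampler, with a number of iterations that is still quadratic. Recent related work includes \cite{LO26} on hit-and-run and \cite{GSTY26} on polytopes.

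\subsection{Reflection and Ballistic Relaxation}

Reflection at the boundary is used in the billiard walk \citep{GP14} and in reflective Hamiltonian Monte Carlo \citep{PP14,CFPT23}. Reflecting at a point \emph{outside} the domain goes back to \cite{Neal03}. With a reversal upon failure, it appears in \cite{Skilling12} and \cite{ShT22}. Our basic step belongs to this family, and we claim no novelty for its invariance.

Ballistic relaxation of continuous-time dynamics under convexity was established by \cite{CLW23} and \cite{LW22}. The closest result to ours is that of \cite{EL24}, which covers exact specular reflection at a smooth convex boundary. It does not by itself give an algorithm in the oracle model. Finitely many queries do not locate a boundary point or its normal exactly, and billiard trajectories can amplify errors exponentially in the number of collisions. In addition, that proof uses test functions with a Neumann boundary condition, which an inexact normal does not respect.

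We use a Brenier potential as the test function instead. The use of the Brenier map in hypocoercivity, along with the log-determinant inequality in Supplement Section~\ref{sec:average}, follows \cite{Lu26}; see also \cite{MW26} and \cite{BR26}. The new points here are that one fixed potential suffices, that it has the correct sign at \emph{every} separating hyperplane, and that reversals are rare on every convex body.

\section{Reflective Epigraph Sampling (RES)}

We develop the sampler in three steps. We first make the potential linear, then define a deterministic step with reflection and negation, and finally combine such steps into flights of random length. The sampler is given numbers $r,\sigma,R>0$ with $r/\sqrt n\le\sigma\le R$ such that, for $X\sim\pi$,
\begin{equation}\label{eq:assume}
\E|X|^2\le R^2,\qquad \cov(X)\preceq\sigma^2I,\qquad f\le\inf f+2n\ \text{ on }B(0,r).
\end{equation}
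It is also given an accuracy $\delta\in(0,1/2)$.

\subsection{Auxiliary Variable Scheme}\label{sec:aux}

Subtract a constant so that $f(0)=0$. Introduce a height $\zeta=f(x)+\xi$, where $\xi$ is an independent standard exponential variable. The pair $(x,\zeta)$ has density proportional to $e^{-\zeta}\one\{\zeta\ge f(x)\}$. We restrict it to the region
\begin{equation}\label{eq:trunc}
f(x)\le\zeta\le 4n/\delta,\qquad |x|\le R\sqrt{n/\delta},
\end{equation}
and change variables to $q=r^{-1}\big(x,\ \sigma(\zeta-3n)/\sqrt n\big)\in\R^d$, where $d=n+1$. Let $\Omega$ be the image of the region \eqref{eq:trunc}. The target becomes
\[
\Pi(dq)\propto e^{-\ip gq}\one_\Omega(q)\,dq,\qquad g=(r\sqrt n/\sigma)e_d .
\]
One query to $f$ decides whether $y\in\Omega$. If $y\notin\Omega$, it also yields a unit vector $\nu(y)$ with
\begin{equation}\label{eq:sep}
\ip{\nu(y)}{q-y}\le0\qquad\text{for all }q\in\Omega .
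\end{equation}

\begin{lemma}\label{lem:lift}
The region \eqref{eq:trunc} has probability at least $1-\delta$. The set $\Omega$ is compact and convex, with $B(0,1)\subset\Omega\subset B(0,D)$ for $D=CR\sqrt n/(r\delta)$. Moreover, $\Lambda=-\min_\Omega\ip gq$ is at most $5n$, and the Poincar\'e constant of $\Pi$ is at most $\tau^2$ for $\tau=C(\sigma/r)\sqrt{\log n}$.
\end{lemma}

We collect these parameters in $\Gamma=d+\Lambda+D+\tau+1/\tau$. Note that $|g|\le\Lambda$, because $\Omega$ contains the unit ball.

\subsection{Reflection and Momentum Negation}

Add a momentum $v\sim\gamma$ in $\R^d$. The augmented target $\bar\Pi=\Pi\otimes\gamma$ has Hamiltonian $H(q,v)=\ip gq+|v|^2/2$. Because the potential is linear, the free flow is explicit:
\[
\Phi_s(q,v)=(q+sv-s^2g/2,\ v-sg).
\]
For a step size $h>0$, we define a map $\Psi_h$ on $\Omega\times\R^d$. Let $(y,u)=\Phi_h(q,v)$.
\begin{itemize}
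\item[(i)] If $y\in\Omega$, set $\Psi_h(q,v)=(y,u)$.
\item[(ii)] If $y\notin\Omega$, let $\nu=\nu(y)$, $u'=u-2\ip u\nu\nu$ and $(z,v')=\Phi_h(y,u')$. If $z\in\Omega$, set $\Psi_h(q,v)=(z,v')$.
\item[(iii)] If $y\notin\Omega$ and $z\notin\Omega$, set $\Psi_h(q,v)=(q,-v)$.
\end{itemize}
We call cases (ii) and (iii) \emph{collisions}, and case (iii) a \emph{rejection}. Each proposal conserves $H$, so the generalized Metropolis--Hastings probability is $1$ if the proposal lies in $\Omega$ and $0$ otherwise.

\begin{proposition}\label{prop:gdb}
For every $h>0$, the map $J\Psi_h$ is an involution preserving $\bar\Pi$. In particular, $\bar\Pi$ is stationary for $\Psi_h$.
\end{proposition}

Rejections destroy ballistic motion, so they must be much rarer than collisions. This holds for every convex $\Omega$ and every oracle.

\begin{proposition}\label{prop:rare}
Let $h\le\Gamma^{-2}$. Under $\bar\Pi$, a collision has probability at most $Ch(d+\Lambda)$. For each fixed $v$ and $q\sim\Pi$, a rejection has probability at most $\Gamma^C\{h(1+|v|)\}^{6/5}$.
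\end{proposition}

The exponent $6/5$ matters only in that it exceeds $1$. A trajectory of fixed duration has order $1/h$ steps, so its expected number of rejections is polynomially small in $h$.

\subsection{Random Flights}

Choose an integer $N\ge2$ and set $h=\tau/N$. Algorithm~\ref{algo:RES} defines a Markov kernel $P$ on $\Omega$. By Proposition~\ref{prop:gdb}, $P$ is reversible with respect to $\Pi$, and it is positive semidefinite because it is lazy. Let $\D(F)=\ip F{(I-P)F}_{L^2(\Pi)}$ be its Dirichlet form.

\begin{algorithm}[tbp]
With current state $q\in\Omega$, draw $v\sim\gamma$ and do one of the following.
\begin{itemize}
\item With probability $1/2$, leave $(q,v)$ unchanged.
\item With probability $1/4$ (a flight), draw $L$ uniformly from $\{0,\ldots,2N-1\}$ and apply $\Psi_h$ a total of $L$ times. Locate each collision by bisection over the step index.
\item With probability $1/4$ (a short step), draw $s$ uniformly from $(0,h)$ and apply $\Psi_s$ once.
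\end{itemize}
Return the new state and discard the momentum.
\caption{One iteration of Reflective Epigraph Sampling}
\label{algo:RES}
\end{algorithm}

\begin{proposition}\label{prop:gap}
Let $h=\tau/N\le\Gamma^{-2}$. For every bounded function $F$ with $\Pi$-mean zero,
\[
\|F\|_{L^2(\Pi)}^2\le C\,\D(F)+\Gamma^Ch^{1/5}\|F\|_\infty^2 .
\]
\end{proposition}

We make two remarks. First, the constant in front of $\D(F)$ is absolute, and the remainder can be made negligible at a logarithmic cost. Second, the short step is a technical convenience. It controls oscillations of $F$ below the scale $h$ and costs at most two queries.

\section{Query Complexity}

\subsection{Sampling from a Warm Start}

The complete sampler lifts its input as in Section~\ref{sec:aux}, performs $O(\log(1/\delta))$ iterations of Algorithm~\ref{algo:RES}, and returns the $x$-coordinate.

\begin{theorem}\label{thm:warm}
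Assume \eqref{eq:assume}. The parameters of RES can be chosen, depending only on $(n,r,\sigma,R,\delta)$, so that the following holds for every $M\ge1$ and every $M$-warm input. The output is within $M\delta$ of $\pi$ in total variation, and the expected number of queries is at most
\[
CM\,\frac{n\sigma}{r}\sqrt{\log n}\,\log^2\frac{nR}{r\delta}.
\]
\end{theorem}

\begin{corollary}\label{cor:iso}
Every isotropic log-concave distribution satisfies \eqref{eq:assume} with $r=1/4$, $\sigma=1$ and $R=\sqrt n$. Hence it can be sampled within total variation $\varepsilon\in(0,1/2)$ from an $M$-warm start with
$O\big(Mn\sqrt{\log n}\,\log^2(nM/\varepsilon)\big)$ expected first-order queries.
\end{corollary}

\subsection{Lower Bound}

The dependence on $n$ in Corollary~\ref{cor:iso} is optimal up to logarithmic factors, even for uniform distributions.

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large. Suppose that a randomized algorithm, for every isotropic convex body in $\R^n$, every separation oracle and every $2$-warm input, returns a point within $10^{-5}$ of uniform in total variation. Then for some such body, oracle and input, it makes at least $cn/\log n$ queries in expectation.
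\end{theorem}

\subsection{Cold Start and Volume}

We combine RES with Gaussian cooling \citep{CV18}.

\begin{theorem}\label{thm:cold}
Let $K$ be a convex body with $B(0,1)\subset K\subset B(0,R)$, given by a separation oracle, and let $\varepsilon\in(0,1/2)$.
\begin{itemize}
\item[(i)] A point within $\varepsilon$ of uniform in total variation can be generated with $\tilde O(nR)$ expected queries, with no warm start.
\item[(ii)] With probability at least $3/4$, the volume of $K$ can be estimated within a factor $1\pm\varepsilon$ using $\tilde O(n^{3/2}R/\varepsilon^2)$ queries.
\end{itemize}
\end{theorem}

A body is well-rounded if it contains $B(0,1)$ and a uniform point satisfies $\E|X|^2=O(n)$; isotropic bodies are examples. By the exponential tail bound for log-concave distributions \citep{LV07}, a ball of radius $O(\sqrt n\log(1/\varepsilon))$ contains all but an $\varepsilon$ fraction of such a body. The two bounds then become $\tilde O(n^{3/2})$ and $\tilde O(n^2/\varepsilon^2)$.

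\section{Conclusion}

The first-order query complexity of isotropic log-concave sampling from a warm start is $n$, up to logarithmic factors. The upper bound rests on generalized detailed balance, which makes an inexact reflection exactly invariant, so that the discrete sampler never has to be compared with an ideal billiard. Several questions remain. Our bounds do not include the cost of rounding an arbitrary body, and they do not improve the known bounds when only membership queries are available. From a cold start in an isotropic body, we obtain $\tilde O(n^{3/2})$ queries, and it would be interesting to know whether $\tilde O(n)$ suffice.

\clearpage
\appendix

\begin{center}
{\Large Supplementary Material for}\\[3pt]
{\Large ``Reflective Epigraph Sampling''}
\end{center}

\section{Standard Facts}

We use the following published results.

\begin{itemize}
\item[(F1)] Let $\mu$ and $\Pi$ have densities on $\R^d$, supported in a compact convex set $\Omega$. There is a convex $\psi:\R^d\to\R$, all of whose subgradients lie in $\Omega$, such that any Borel selection $T\in\partial\psi$ pushes $\mu$ to $\Pi$ \citep{Brenier91}. The map $T$ is differentiable almost everywhere, with a symmetric derivative $A\succeq0$ \citep[Theorem 14.25]{Villani09}. The densities satisfy $\mu(q)=\Pi(T(q))\det A(q)$ for $\mu$-almost every $q$ \citep[Theorem 4.4]{McCann97}.
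\item[(F2)] A log-concave distribution on $\R^d$, $d\ge2$, with covariance $\Sigma$ has Poincar\'e constant at most $C\|\Sigma\|_{\mathrm{op}}\log d$ \citep{Klartag23}.
\item[(F3)] If $X$ has a log-concave density proportional to $e^{-U}$ on $\R^d$, then $\E U(X)-\inf U\le d$ and $\var\,U(X)\le d$ \citep{FMW16}.
\item[(F4)] A density proportional to $e^{-\beta|x|^2/2}$ on a convex body has Poincar\'e constant at most $1/\beta$ \citep{BL76}.
\item[(F5)] An isotropic log-concave density on $\R$ is at most $1$ \citep[Lemma 5.5]{LV07}.
\item[(F6)] For a convex body $L\subset\R^d$, let $L_{-\ell}=\{c:B(c,\ell)\subset L\}$. Then $\vol(L)-\vol(L_{-\ell})\le\ell\,\area(L)$ and $\vol(L+B(0,\ell))\ge\vol(L)+\ell\,\area(L)$. Surface area is monotone under inclusion of convex bodies. If $L$ contains a ball of radius $r_1$, then $\area(L)\le d\,\vol(L)/r_1$ \citep{Schneider14}.
\end{itemize}

\section{Properties of the Epigraph and the Reflection Step}

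\subsection{Proof of Lemma~\ref{lem:lift}}

Since $f(0)=0$, assumption \eqref{eq:assume} gives $-2n\le\inf f\le0$ and $f\le2n$ on $B(0,r)$. Apply (F3) to the untruncated pair $(x,\zeta)$. This gives $\E\zeta-\inf f\le n+1$ and $\var(\zeta)\le n+1$. By Markov's inequality, each of the events $\zeta>4n/\delta$ and $|x|>R\sqrt{n/\delta}$ has probability at most $\delta/2$.

If $|q|\le1$, then $|x|\le r$ and $|\zeta-3n|\le r\sqrt n/\sigma\le n$, so \eqref{eq:trunc} holds. Hence $B(0,1)\subset\Omega$. Convexity, compactness and the bound on $D$ follow from \eqref{eq:trunc}. Since $\ip gq=\zeta-3n$, we have $\Lambda\le3n-\inf f\le5n$.

Before truncation, the two diagonal blocks of $\cov(q)$ have norms at most $\sigma^2/r^2$ and $2\sigma^2/r^2$, so $\|\cov(q)\|_{\mathrm{op}}\le3\sigma^2/r^2$. Conditioning on an event of probability at least $1/2$ at most doubles every variance. The bound on $\tau$ now follows from (F2). \qed

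\subsection{Generalized Detailed Balance: Proof of Proposition~\ref{prop:gdb}}

Define $\mathcal R(y,u)=(y,u-2\ip u{\nu(y)}\nu(y))$ for $y\notin\Omega$, and let $\mathcal R$ be the identity for $y\in\Omega$. The maps $\Phi_h$, $J$ and $\mathcal R$ are Borel bijections of $\R^{2d}$ that preserve both Lebesgue measure and $H$. For $\mathcal R$, this follows from Fubini's theorem and needs no regularity of $\nu$. Moreover, $J\Phi_hJ=\Phi_h^{-1}$ and $J\mathcal RJ=\mathcal R=\mathcal R^{-1}$. Hence $J\Phi_h$ and $J\Phi_h\mathcal R\Phi_h$ are involutions preserving $e^{-H}dq\,dv$.

Partition $\Omega\times\R^d$ according to cases (i)--(iii). On the first part, $J\Psi_h=J\Phi_h$. It maps this part into itself, because the trajectory from $(y,-u)$ returns to $q\in\Omega$. On the second part, $J\Psi_h=J\Phi_h\mathcal R\Phi_h$. It maps this part into itself, because the trajectory from $(z,-v')$ meets the same point $y\notin\Omega$ and then returns to $q$. On the third part, $J\Psi_h$ is the identity. \qed

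\medskip
It follows that $J\Psi_h^L$ is also an involution preserving $\bar\Pi$, for every $L\ge0$. It exchanges the initial and final states of a flight, which proves that $P$ is reversible.

\subsection{Collisions and Rejections: Proof of Proposition~\ref{prop:rare}}

Write $U(q)=\ip gq$ and $Z=\int_\Omega e^{-U}$, and let $\mathbf n$ be the outer unit normal of $\Omega$. The condition $h\le\Gamma^{-2}$ gives $h|g|\sqrt d\le1$.

\paragraph{Collisions.}
Since $B(0,1)\subset\Omega$, we have $\ip b{\mathbf n(b)}\ge1$ on $\partial\Omega$. By the divergence theorem,
\begin{equation}\label{eq:flux}
\int_{\partial\Omega}e^{-U}dS\le\int_{\partial\Omega}\ip b{\mathbf n}e^{-U}dS=\int_\Omega(d-U)e^{-U}\le(d+\Lambda)Z .
\end{equation}
Let $w=hv-h^2g/2$. If $q\in\Omega$ and $q+w\notin\Omega$, then $q=b-sw$ for an exit point $b\in\partial\Omega$ and some $s\in[0,1]$. The area formula gives
\[
\Pi\{q:q+w\notin\Omega\}\le Z^{-1}e^{|g||w|}\int_{\partial\Omega}\ip w{\mathbf n}_+e^{-U}dS .
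\]
For $v\sim\gamma$, we have $\E e^{2|g||w|}\le C$ and $\E\ip w{\mathbf n}^2\le2h^2$. The first claim follows from the Cauchy--Schwarz inequality and \eqref{eq:flux}.

\paragraph{Rejections.}
Fix $v$, and put $a=h(1+|v|)$, $\ell=a^{3/5}$ and $b=10a^{6/5}$. If $b>\ell$, then $a^{6/5}>1/100$ and the claim is trivial. So assume that $b\le\ell$, which implies $a\le\ell$. We first show that there is no rejection when
\[
q\in G=\Omega_{-\ell}+B(0,\ell-b).
\]
Let $B(c,\ell)\subset\Omega$ and $|q-c|\le\ell-b$, and suppose that $y\notin\Omega$. Applying \eqref{eq:sep} to the point $c+\ell\nu$ gives $\ip\nu{y-c}\ge\ell$. Since $|y-q|\le a$, we obtain $\ip\nu{q-c}\ge\ell-a\ge0$. Hence the component of $q-c$ orthogonal to $\nu$ has norm at most $\sqrt{2\ell a}$. On the other hand,
\[
z-q=h(u+u')=2h(u-\ip u\nu\nu)
\]
is orthogonal to $\nu$ and has norm at most $2a$. Therefore
\[
|z-c|^2\le(\ell-b)^2+4a\sqrt{2\ell a}+4a^2\le\ell^2-\ell b+(4\sqrt2+4)a^{9/5}\le\ell^2 ,
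\]
so that $z\in\Omega$.

It remains to bound $\Pi(\Omega\setminus G)$. Let $L\subset\Omega$ be a convex body containing a ball of radius $r_1>\ell$. Then $L_{-\ell}$ contains a translate of $(1-\ell/r_1)L$, so $\area(L_{-\ell})\ge(1-d\ell/r_1)\area(L)$. The set $L_{-\ell}+B(0,\ell-b)$ is contained in $L\cap G$. By (F6),
\begin{equation}\label{eq:steiner}
\vol(L\setminus G)\le\ell\,\area(L)-(\ell-b)\area(L_{-\ell})\le\frac d{r_1}\Big(b+\frac{d\ell^2}{r_1}\Big)\vol(L).
\end{equation}
The resulting bound on $\vol(L\setminus G)$ is trivially true when $r_1\le\ell$.

Apply this to $L_j=\{q\in\Omega:U(q)+\Lambda\le j\}$ for $j=1,2,\ldots$. Shrinking $B(0,1)$ toward a minimizer of $U$ shows that each $L_j$ contains a ball of radius $r_1=1/(1+2\Lambda)$. Hence $\vol(L_j\setminus G)\le\Gamma^Ca^{6/5}\vol(L_j)$. On $\Omega$ we have
\[
e^{-U-\Lambda}\le\sum_{j\ge1}e^{1-j}\one_{L_j}\le5e^{-U-\Lambda}.
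\]
Summing over $j$ gives $\Pi(\Omega\setminus G)\le5\Gamma^Ca^{6/5}$. \qed

\section{Ballistic Relaxation: Proof of Proposition~\ref{prop:gap}}

By homogeneity, assume that $\|F\|_\infty=1/2$. Norms without a subscript are in $L^2(\Pi)$ or $L^2(\bar\Pi)$. We write $\D=\D(F)$, and $O^*(h^\alpha)$ for a quantity bounded in absolute value by $\Gamma^Ch^\alpha$. Let $(Q_0,V_0)\sim\bar\Pi$ and $(Q_j,V_j)=\Psi_h^j(Q_0,V_0)$. This sequence is stationary.

The plan is to follow the mean of a transport potential along a trajectory weighted by $1+F(Q_0)$. If $\D$ is small, this mean has a negative acceleration of order $\|F\|^2$, and yet it can hardly move. Comparing the two statements bounds $\|F\|$.

\subsection{Bounds from the Dirichlet Form}

Write $(q(s),v(s))=\Phi_s(q,v)$. Let $\mathcal C$ be the set of $(q,v)$ such that $q(s)\in\Omega$ for all $s\in[0,h]$. For $0<a<1$, the set $(1-a)\Omega$ lies in $\Omega_{-a}$, and its $\Pi$-measure is at least $(1-a)^de^{-a\Lambda}\ge1-a(d+\Lambda)$. Taking $a=h(1+|v|)$ gives $\Pi\{q:(q,v)\notin\mathcal C\}\le h(1+|v|)(d+\Lambda)$. Consequently,
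\begin{equation}\label{eq:clean}
\int_{\mathcal C^c}(1+|v|^2)\,d\bar\Pi=O^*(h).
\end{equation}
Define
\[
\mathcal E_j=\E\{F(Q_j)-F(Q_0)\}^2,\qquad S(s)=\int_{\mathcal C}\{F(q(s))-F(q)\}^2d\bar\Pi .
\]
By the definition of $P$,
\[
8\D\ge\frac1{2N}\sum_{i<2N}\mathcal E_i+\frac1h\int_0^hS(s)\,ds .
\]
Stationarity gives $\mathcal E_j\le2\mathcal E_i+2\mathcal E_{i+j}$. Averaging over $0\le i<N$, we obtain
\begin{equation}\label{eq:dirichlet}
\mathcal E_j\le64\D\quad(0\le j\le N),\qquad \frac1h\int_0^hS(s)\,ds\le8\D .
\end{equation}

\subsection{The Transport Potential}

Let $\rho=1+F\in[1/2,3/2]$ and $\mu=\rho\Pi$. Take $\psi$, $T$ and $A$ from (F1). The Jacobian equation reads
\begin{equation}\label{eq:MA}
\log\det A(q)+\ip g{q-T(q)}=\log\rho(q)\qquad\text{for almost every }q\in\Omega .
\end{equation}
Define
\[
\varphi(q)=|q|^2/2-\psi(q),\qquad p(q,v)=\ip{q-T(q)}v .
\]
Convexity of $\psi$ gives, for all $q$ and $q'$,
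\begin{equation}\label{eq:semi}
\varphi(q')-\varphi(q)\le\ip{q-T(q)}{q'-q}+|q'-q|^2/2 .
\end{equation}
Let $W^2=\int|q-T(q)|^2d\mu$. Since $\rho\ge1/2$, the Poincar\'e inequality gives $\var_\Pi(\varphi)\le2\tau^2W^2$. Taking $q'=T(q)$ in \eqref{eq:semi} gives
\[
W^2/2\le\int(\varphi-\varphi\circ T)\,d\mu=\int F\varphi\,d\Pi\le\|F\|\,\var_\Pi(\varphi)^{1/2}.
\]
Combining these two bounds, we obtain
\begin{equation}\label{eq:varphi}
\var_\Pi(\varphi)^{1/2}\le4\tau^2\|F\| .
\end{equation}

\subsection{The Change of $p$ in One Step}

\paragraph{Free arcs.}
Let $k(s)=\ip{T(q(s))}{v(s)}$. For $s<t$, put $\bar v=v((s+t)/2)$, so that $q(t)-q(s)=(t-s)\bar v$. Monotonicity of $T$ gives
\[
k(t)-k(s)=\ip{T(q(t))-T(q(s))}{\bar v}-\frac{t-s}2\ip g{T(q(t))+T(q(s))}\ge-(t-s)|g|D .
\]
Thus $k(s)+|g|Ds$ is nondecreasing, and so $k(h)-k(0)\ge\int_0^hk'(s)\,ds$. By Fubini's theorem, for almost every $(q,v)$ the map $T$ is differentiable at $q(s)$ for almost every $s$. At such times, $k'=\ip v{Av}-\ip gT$. Since the derivative of $\ip{q(s)}{v(s)}$ is $|v(s)|^2-\ip g{q(s)}$, we obtain, for almost every $(q,v)$,
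\begin{equation}\label{eq:free}
p(\Phi_h(q,v))-p(q,v)\le\int_0^h\mathcal G(\Phi_s(q,v))\,ds,
\end{equation}
where
\[
\mathcal G(q,v)=\ip v{(I-A(q))v}-\ip g{q-T(q)} .
\]
The bound $k(h)-k(0)\ge-h|g|D$ also shows that $p$ increases by at most $h\Gamma^C(1+|v|^2)$ on each of the one or two free arcs in any step started from $(q,v)\in\Omega\times\R^d$.

\paragraph{Reflections.}
At the outside point $y$,
\[
p(y,u')-p(y,u)=-2\ip u\nu\ip\nu{y-T(y)} .
\]
Since $T(y)\in\Omega$, condition \eqref{eq:sep} gives $0\le\ip\nu{y-T(y)}\le|y|+D$. Since $q\in\Omega$ and $y-q=h(u+hg/2)$, it also gives $\ip u\nu\ge-h|g|/2$. Hence a reflection increases $p$ by at most $h|g|(|y|+D)$, whichever separating hyperplane is used.

\paragraph{Rejections.}
A rejection increases $p$ by at most $4D|v|$. By Proposition~\ref{prop:rare}, the $\bar\Pi$-integral of $4D|v|$ over the rejections is $O^*(h^{6/5})$.

\medskip
Write $p_j=p(Q_j,V_j)$. Because $\Psi_h$ is invertible, $\rho(Q_0)=w_j(Q_j,V_j)$ for a function $w_j$ with values in $[1/2,3/2]$. We use \eqref{eq:free} on $\mathcal C$. Off $\mathcal C$, we use the crude bounds above together with \eqref{eq:clean}. This gives
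\begin{equation}\label{eq:pstep}
\E[\rho(Q_0)(p_{j+1}-p_j)]\le\int_0^h\Big(\int\omega_{j,s}\,\mathcal G\,d\bar\Pi\Big)ds+O^*(h^{6/5}).
\end{equation}
Here $\omega_{j,s}$ equals $w_j\circ\Phi_{-s}$ on $\Phi_s(\mathcal C)$ and zero elsewhere. We have used that $\Phi_s$ preserves $e^{-H}dq\,dv$ and maps $\mathcal C$ into $\Omega\times\R^d$.

\subsection{Averaging over the Momentum}\label{sec:average}

Fix $j<N$ and $s$, and write $\omega=\omega_{j,s}$. This function takes values in $\{0\}\cup[1/2,3/2]$, and $\bar\Pi\{\omega=0\}=\bar\Pi(\mathcal C^c)=O^*(h)$. Let $\bar\omega(q)=\int\omega(q,v)\,d\gamma(v)$. Call $q$ \emph{regular} if $\gamma\{v:\omega(q,v)=0\}\le1/12$. By Markov's inequality, the other points have $\Pi$-measure $O^*(h)$.

Let $q$ be a regular point satisfying \eqref{eq:MA}. Use an orthonormal eigenbasis of $A(q)$, with eigenvalues $\lambda_i>0$, and put $c_i=\int\omega v_i^2\,d\gamma$. By the Cauchy--Schwarz inequality, $c_i\ge\frac12(1-\sqrt{3/12})=1/4$. Maximizing over $\lambda_i$, and then using $\log x\le x-1$, we get
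\[
(1-\lambda_i)c_i+\bar\omega\log\lambda_i\le c_i-\bar\omega+\bar\omega\log\frac{\bar\omega}{c_i}\le\frac{(c_i-\bar\omega)^2}{c_i}\le4(c_i-\bar\omega)^2 .
\]
The functions $(v_i^2-1)/\sqrt2$ are orthonormal in $L^2(\gamma)$ and have mean zero. By Bessel's inequality,
\[
\sum_i(c_i-\bar\omega)^2\le2\int\{\omega(q,v)-\rho(q)\}^2d\gamma(v).
\]
Summing over $i$ and using \eqref{eq:MA}, we obtain
\[
\int\omega\,\mathcal G\,d\gamma\le-\bar\omega\log\rho+8\int(\omega-\rho)^2d\gamma .
\]
At the remaining points we use $\mathcal G\le|v|^2+2|g|D$.

Since $|F|\le1/2$, we have $|\log\rho|\le2|F|$ and $\int\rho\log\rho\,d\Pi\ge\|F\|^2/3$. Integrating over $q$ gives
\begin{align*}
\int\omega\,\mathcal G\,d\bar\Pi&\le-\tfrac13\|F\|^2+2\|F\|\,\|\omega-\rho\|+8\|\omega-\rho\|^2+O^*(h)\\
&\le-\tfrac14\|F\|^2+20\|\omega-\rho\|^2+O^*(h).
\end{align*}
Undoing the change of variables, and inserting $F(Q_j)$ between the two values being compared, shows that
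\[
\|\omega-\rho\|^2\le2\mathcal E_j+2S(s)+O^*(h).
\]
Substituting into \eqref{eq:pstep} and using \eqref{eq:dirichlet}, we conclude that
\begin{equation}\label{eq:accel}
\E[\rho(Q_0)(p_{j+1}-p_j)]\le h\big\{-\tfrac14\|F\|^2+C\D+O^*(h^{1/5})\big\},\qquad0\le j<N .
\end{equation}

\subsection{Completion of the Proof}

On $\mathcal C$, the displacement in one step is $hv-h^2g/2$. In all cases, its norm is at most $2h(1+|v|)$. By \eqref{eq:semi} and \eqref{eq:clean},
\[
\E[\rho(Q_0)\{\varphi(Q_{j+1})-\varphi(Q_j)\}]\le h\,\E[\rho(Q_0)p_j]+O^*(h^2).
\]
Moreover, $\E[\rho(Q_0)p_0]=0$, since $V_0$ is centered and independent of $Q_0$. We now sum \eqref{eq:accel} twice. As $\tau^2/4\le h^2N(N-1)/2\le\tau^2/2$ and $\tau,1/\tau\le\Gamma$, this gives
\begin{equation}\label{eq:upper}
\E[\rho(Q_0)\{\varphi(Q_N)-\varphi(Q_0)\}]\le\tau^2\big\{-\tfrac1{16}\|F\|^2+C\D+O^*(h^{1/5})\big\}.
\end{equation}
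By stationarity, the left-hand side equals
\[
\E\Big[\{F(Q_0)-F(Q_N)\}\Big\{\varphi(Q_N)-\int\varphi\,d\Pi\Big\}\Big].
\]
By \eqref{eq:dirichlet} and \eqref{eq:varphi}, this is at least $-32\tau^2\sqrt\D\,\|F\|$. Comparing with \eqref{eq:upper} gives
\[
\tfrac1{16}\|F\|^2\le32\sqrt\D\,\|F\|+C\D+O^*(h^{1/5}),
\]
and hence $\|F\|^2\le C\D+O^*(h^{1/5})$. \qed

\section{Sampling from a Warm Start}

\subsection{Proof of Theorem~\ref{thm:warm}}

\paragraph{Accuracy.}
Lift the input $x$ to $(x,\zeta)$. If \eqref{eq:trunc} fails, return $x$. This happens with probability at most $M\delta$. On the complementary event, the law of $q$ has a sub-probability density $\rho_0\le M$ with respect to $\Pi$. Let $F=\rho_0-\int\rho_0\,d\Pi$, so that $\|F\|_\infty\le M$.

Since $0\preceq P\preceq I$, Proposition~\ref{prop:gap} gives
\[
\|PF\|^2\le\|F\|^2-\D(F)\le(1-c)\|F\|^2+c\,\Gamma^Ch^{1/5}\|F\|_\infty^2 .
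\]
The kernel $P$ does not increase supremum norms. Iterating gives
\[
\|P^kF\|^2\le(e^{-ck}+\Gamma^Ch^{1/5})M^2 .
\]
By Lemma~\ref{lem:lift}, $\Gamma\le\{nR/(r\delta)\}^C$. We can therefore choose $k=O(\log(1/\delta))$ and $N$ with $\log N=O(\log\{nR/(r\delta)\})$ so that $\|P^kF\|\le M\delta$. Including the two truncation errors, the output is within $3M\delta$ of $\pi$. We then replace $\delta$ by $\delta/3$.

\paragraph{Cost.}
Along a free arc, $x$ is affine in time and $\zeta$ is concave in time. Hence the times at which $f(x)\le\zeta$ and $|x|\le R\sqrt{n/\delta}$ form an interval, and the first grid time outside this interval is found by bisection with $O(\log N)$ queries. The first grid time at which $\zeta>4n/\delta$ is computed without any query. The earlier of these two times is the next collision, which takes two further queries. Thus a flight with $m$ collisions costs $O((1+m)\log N)$ queries.

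At every step of every flight, the density of $(q,v)$ with respect to $\bar\Pi$ is at most $M$. By Proposition~\ref{prop:rare}, the expected number of collisions in a flight is at most
\[
2NM\cdot Ch(d+\Lambda)\le CMn\tau .
\]
Since $n\tau\ge1$, the expected total number of queries is $O(Mn\tau k\log N)$, which is the stated bound. \qed

\subsection{Proof of Corollary~\ref{cor:iso}}

Only the last condition in \eqref{eq:assume} requires a proof. Consider the compact convex set
\[
\mathcal Z=\{\E[w(X)X]:0\le w\le2,\ \E w(X)=1\}.
\]
For a unit vector $\theta$, let $Y=\ip\theta X$ have median $y_0$. Taking $w=2\cdot\one\{Y>y_0\}$ shows that the support function of $\mathcal Z$ at $\theta$ is at least $\E|Y-y_0|$. By (F5), this is at least $1/4$. Hence $B(0,1/4)\subset\mathcal Z$. By Jensen's inequality and (F3),
\[
f(\E[w(X)X])-\inf f\le\E[w(X)\{f(X)-\inf f\}]\le2n .
\]
Now apply Theorem~\ref{thm:warm} with $\delta=\varepsilon/M$. \qed

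\section{Lower Bound: Proof of Theorem~\ref{thm:lower}}

We hide a random orthonormal frame, a device familiar from oracle lower bounds in optimization \citep{NY83}. Let $O$ be a Haar orthogonal matrix with columns $u_1,\ldots,u_n$, and let $K=O[-\sqrt3,\sqrt3]^n$. This body is isotropic. At a point outside $K$, the oracle returns the normal $\pm u_i$ of the violated constraint with the smallest index. The input is $X=O\xi$, where $\xi$ is uniform on the cube and independent of $O$. Write $X'=O\xi'$ for the output, and put $\varepsilon_0=10^{-5}$.

\paragraph{A correct algorithm finds a new direction.}
Fix $O$. Let $a$ be a function with $|a|\le1$ and mean $\bar a$ under the uniform distribution on $K$. Both $1$ and $1+(a-\bar a)/2$ are $2$-warm densities. Applying the guarantee to each of them gives
\[
|\E[\{a(X)-\bar a\}b(X')]|\le8\varepsilon_0\|b\|_\infty
\]
for every bounded $b$. Take $a=\xi_i\xi_j/3$ and $b=\xi_i'\xi_j'\one_K(X')$, and sum over $i$ and $j$. We obtain
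\[
\E[\ip X{X'}^2\one_K(X')]\le3n+72\varepsilon_0n^2 .
\]
Suppose that, for every $O$, the expected number of queries is at most $k/10$. Use Markov's inequality for the last display and for the number of queries, and the law of large numbers for the squared norm of a uniform point. For large $n$, with probability at least $1/2$, the algorithm makes at most $k$ queries and
\begin{equation}\label{eq:event}
X'\in K,\qquad|X|^2\ge0.9n,\qquad|X'|^2\ge0.9n,\qquad|\ip X{X'}|\le0.1n .
\end{equation}

\paragraph{Few queries cannot find one.}
Let $k\le n/100$. Each answer has a label in $\{0,\pm1,\ldots,\pm n\}$, where $0$ means membership. Fix a sequence of $k$ labels, and let $\mathcal I$ be the set of indices that appear in it. Run the algorithm with the answers prescribed by these labels, whether or not they are correct. Define its output to be $0$ if it does not stop within $k$ queries. This output $X'$ depends only on $X$, on $(u_i)_{i\in\mathcal I}$ and on the internal randomness. Condition on all of these and on $\xi$. Then
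\[
\xi'=\alpha+t\theta ,
\]
where $\alpha\in E=\mathrm{span}\{\xi,\ e_i:i\in\mathcal I\}$ and $t\ge0$ are determined, and $\theta$ is uniform on the unit sphere of $E^\perp$.

Let $\eta$ be the restriction of $\xi$ to the coordinates outside $\mathcal I$. If \eqref{eq:event} holds, then $|\eta|^2\ge0.87n$ and $|\ip\eta{\xi'}|\le0.13n$. Hence, outside $\mathcal I$, the vector $\alpha$ equals $\lambda\eta$ with $|\lambda|\le0.15$, and
\[
|\alpha|^2\le3k+(0.13n)^2/(0.87n)\le0.05n .
\]
It follows that $t^2\ge0.85n$ and $t\|\theta\|_\infty\le\sqrt3+0.15\sqrt3\le2$. Thus \eqref{eq:event} requires both $|\eta|^2\ge0.87n$ and $\|\theta\|_\infty\le2.2/\sqrt n$.

Represent $\theta$ as the direction of $Z-\ip Z{\hat\eta}\hat\eta$, where $\hat\eta=\eta/|\eta|$ and $Z$ is standard Gaussian on the coordinates outside $\mathcal I$. Except with probability $2e^{-cn}$, we have $|Z|\le2\sqrt n$ and $|\ip Z{\hat\eta}|\le\sqrt n$. In that case, $\|\theta\|_\infty\le2.2/\sqrt n$ forces
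\[
\|Z\|_\infty\le4.4+\sqrt{3/0.87}\le7 ,
\]
which has probability at most $e^{-cn}$. So, for each fixed sequence of labels, \eqref{eq:event} has probability at most $3e^{-cn}$.

A union bound over the sequences gives $1/2\le3(2n+1)^ke^{-cn}$. This is false for $k=\lfloor c'n/\log n\rfloor$ when $c'$ is small enough. \qed

\section{Cold Start and Volume: Proof of Theorem~\ref{thm:cold}}

\subsection{The Cooling Schedule}

Let $Y=|x|^2/2$, and let $\pi_\beta$ have density $e^{-\beta Y}/Z(\beta)$ on $K$. The separation oracle for $K$ gives a first-order oracle for $\pi_\beta$. By (F4), condition \eqref{eq:assume} holds with $\sigma=\min(\beta^{-1/2},R)$ and $r=\min(1,\sigma\sqrt n)$. So RES for $\pi_\beta$ costs $\tilde O(\max(n\sigma,\sqrt n))$ expected queries from an $O(1)$-warm start.

Set $\delta=\{\varepsilon/(nR)\}^{C_1}$ for a sufficiently large absolute constant $C_1$, and let $\lambda=\log(1/\delta)\ge2$. Start from $\beta_0=2n+4\lambda$. As long as $\beta_iR^2>1$, let
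\[
\beta_{i+1}=\beta_i-\Delta_i,\qquad\Delta_i=\frac{\beta_i}{2\lambda\sqrt{1+\min(n,\beta_iR^2)}} .
\]
Then take one last step, with $\Delta_i=\beta_i$, to $\beta_m=0$. Halving $\beta$ takes $O(\lambda\sqrt{1+\min(n,\beta R^2)})$ steps. Hence $m=\tilde O(\sqrt n)$, and the sum of the warm-start costs over the schedule is $A_0=\tilde O(nR)$.

Write $\pi_i=\pi_{\beta_i}$ and
\[
W_i=\frac{d\pi_{i+1}}{d\pi_i}=\frac{Z(\beta_i)}{Z(\beta_{i+1})}\,e^{\Delta_iY}.
\]
We claim that
\begin{equation}\label{eq:overlap}
\E_{\pi_i}W_i^2\le e^{1/2},\qquad\pi_i\{W_i\notin[e^{-3/2},e]\}\le4\delta .
\end{equation}
For the last step, this follows from $0\le\Delta_iY\le1/2$.

For the other steps, the divergence theorem and $0\in K$ give $\E_{\pi_\beta}|x|^2\le n/\beta$. By (F4),
\[
(\log Z)''(\beta)=\var_{\pi_\beta}(Y)\le\min(n,\beta R^2)/\beta^2 .
\]
For $|u|\le\lambda\Delta_i\le\beta_i/2$, Taylor's theorem then gives
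\[
\log\E_{\pi_i}e^{u(Y-\E_{\pi_i}Y)}\le2u^2\min(n,\beta_iR^2)/\beta_i^2\le1/2 .
\]
Taking $u=\Delta_i$ and using Jensen's inequality shows that
\[
-1/2\le\log W_i-\Delta_i(Y-\E_{\pi_i}Y)\le0 .
\]
Taking $u=2\Delta_i$ proves the first bound in \eqref{eq:overlap}. Taking $u=\pm\lambda\Delta_i$ and using Markov's inequality proves the second.

\subsection{Sampling}

Draw $X_0\sim\mathcal N(0,I/\beta_0)$. It lies in $B(0,1)$ except with probability $2^{n/2}e^{-\beta_0/4}\le\delta$. If $X_0\notin K$, replace it by $0$. Obtain $X_{i+1}$ from $X_i$ by running RES for $\pi_{i+1}$ with accuracy $\delta$.

By \eqref{eq:overlap}, all but $4\delta$ of the mass of $\pi_i$ is dominated by $5\pi_{i+1}$. Theorem~\ref{thm:warm} applies to any measure dominated by a multiple of the target, after normalization. By induction, the law of $X_i$ is within $C(i+1)\delta$ of $\pi_i$ in total variation. Consequently there is an event $B_i$, determined by $X_i$ and an independent uniform variable, such that $\P(B_i^c)\le Cm\delta$ and the law of $X_i$ restricted to $B_i$ is at most $5\pi_{i+1}$.

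Let $B=\bigcap_{i<m}B_i$, and let $\mathcal Q$ be the total number of queries. Then
\begin{equation}\label{eq:budget}
\P(B^c)\le Cm^2\delta,\qquad\E[\mathcal Q\one_B]\le CA_0 .
\end{equation}
Stop the run and return $0$ if it would exceed $C'A_0/\varepsilon$ queries, for a large constant $C'$. Otherwise return $X_m$. By \eqref{eq:budget} and the choice of $\delta$, the run is stopped with probability at most $\varepsilon/2$, and its expected cost is $O(A_0)$. This proves part (i).

\subsection{Volume}

Perform $N_0=\lceil C_2m/\varepsilon^2\rceil$ independent runs, without the stopping rule above. The estimate is
\[
\widehat{\vol}(K)=(2\pi/\beta_0)^{n/2}\prod_{i<m}\big(\text{average of }e^{\Delta_iY(X_i)}\text{ over the runs}\big).
\]
Within one run, let $\tilde W_i=\min\{W_i(X_i),e\}$ and $\bar w_i=\E_{\pi_i}\min(W_i,e)$. By \eqref{eq:overlap} and the Cauchy--Schwarz inequality, $|\bar w_i-1|\le C\sqrt\delta$. Hence $|\E\tilde W_i-1|\le Cm\sqrt\delta$.

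For $i<j$, the law of $X_{j-1}$ weighted by $\tilde W_i\one_{B_{j-1}}$ is at most $5e\,\pi_j$. Theorem~\ref{thm:warm} therefore gives $|\E[\tilde W_i(\tilde W_j-\bar w_j)]|\le Cm\delta$. It follows that
\[
|\E[(\tilde W_i-1)(\tilde W_j-1)]|\le Cm\sqrt\delta\quad(i\ne j),\qquad\E(\tilde W_i-1)^2\le3 .
\]
Let $\epsilon_i$ be the average of $\tilde W_i-1$ over the runs. Both $\E(\sum_i\epsilon_i)^2$ and $\E\sum_i\epsilon_i^2$ are at most $3m/N_0+Cm^3\sqrt\delta$. For large $C_1$ and $C_2$, with probability at least $0.9$ we have $|\sum_i\epsilon_i|\le\varepsilon/4$ and $\sum_i\epsilon_i^2\le\varepsilon^2/16$. On this event, $|\sum_i\log(1+\epsilon_i)|\le\varepsilon/3$.

Except with probability $CN_0m^2\delta$, no $W_i(X_i)$ exceeds $e$ in any run. In that case,
\[
\frac{\widehat{\vol}(K)}{\vol(K)}=\frac{(2\pi/\beta_0)^{n/2}}{Z(\beta_0)}\prod_{i<m}(1+\epsilon_i),
\]
and the first factor lies in $[1,(1-\delta)^{-1}]$. So the estimate is within a factor $1\pm\varepsilon$ with probability at least $0.85$.

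Finally, by \eqref{eq:budget} and Markov's inequality, the runs together exceed a budget of $C'N_0A_0$ queries with probability at most $0.1$. Imposing this budget gives $\tilde O(n^{3/2}R/\varepsilon^2)$ queries and proves part (ii). \qed

\end{document}
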